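\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\N}{\mathbf{N}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{The number of polynomials with fixed degree, bounded height and restricted ramification.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

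\begin{abstract}
We bound the number of irreducible integer polynomials of degree $n$ and height $\leq H$ whose Galois group is $A_n$, or any other group without a transposition, and whose field has no ramified prime of very large norm. The bound saves a factor $H^{cn}$ over the trivial one. We also count polynomials with small field discriminant, and polynomials with prescribed factors modulo primes, with exponents uniform in $n$.
\end{abstract}

\section{Introduction}

Let $\FF_n(H)$ be the set of irreducible polynomials $f\in\Z[x]$ of degree $n$ whose coefficients are coprime and at most $H$ in absolute value, the leading one being positive. It has about $H^{n+1}$ elements. We write $K_f$ for the field generated by a root of $f$, and $\DD_f$ for the absolute value of the discriminant of $K_f$.

Van der Waerden conjectured that only a proportion $O(1/H)$ of polynomials have Galois group other than $S_n$, and this was proved by Bhargava~\cite{bhar}. Among irreducible polynomials the proportion is expected to be far smaller, namely $O(H^{-cn})$ for an absolute constant $c>0$. Widmer~\cite{widmer} proved a bound of this strength for imprimitive groups, and \cite{bhar} contains savings that grow with $n$ for primitive groups other than $A_n$. The alternating group is the hard case. We know of no published bound for it in which the saving grows with $n$.

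Our main result gives a saving of the expected shape when $K_f$ has no very large ramified prime. Throughout, $n\geq 2$ and $H\geq 2$, and implied constants depend only on $n$ (and on $\epsilon$, where it appears).

\begin{thm}\label{th:main}
Let $n\geq 128$. The number of $f\in\FF_n(H)$ such that
\begin{itemize}
\item the Galois group of $f$ contains no transposition, and
\item every prime ideal of $K_f$ ramified over $\Q$ has norm at most $H^{n/128}$
\end{itemize}
is $\ll H^{n+1-n/400}$.
\end{thm}

The first condition holds whenever the discriminant of $f$ is a square, and whenever the Galois group is primitive but not $S_n$. Since $\DD_f\ll H^{2n-2}$, the second condition allows ramified primes as large as a fixed power of the largest possible discriminant. We have not been able to remove it, so the theorem falls short of the expected bound for $A_n$; see Remark~\ref{rem:large}. The numerical constants have not been optimized.

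\medskip

As in \cite{bhar}, the problem is tied to that of counting number fields. The number $N_n(X)$ of fields of degree $n$ and absolute discriminant at most $X$ is conjectured to grow linearly in $X$. Schmidt~\cite{schmidt} bounded it with exponent $(n+2)/4$. Ellenberg and Venkatesh~\cite{ev} lowered this to $\exp(C\sqrt{\log n})$, Couveignes~\cite{couv} to $C(\log n)^3$, and Lemke Oliver and Thorne~\cite{lot} to $C(\log n)^2$. For Theorem~\ref{th:main} we need an exponent that does not grow with $n$ at all. We cannot supply one for all fields, but we can for fields with a small generator.

\begin{thm}\label{th:small}
Let $2\leq\lambda\leq n$ and $X=H^{n/\lambda}$. Then
\[
\#\{f\in\FF_n(H):\DD_f\leq X\}\ll X^{12\log_2(4\lambda)}.
\]
\end{thm}

The polynomials of height $\ll X^{1/(2n-2)}$ show that the count is $\gg X^{1/2}$, so the exponent is correct up to a factor $O(\log\lambda)$. In particular, for each $\epsilon>0$ there is a $\delta>0$ such that, in every large degree, all but $O(H^{\epsilon n})$ polynomials in $\FF_n(H)$ have $\DD_f>H^{\delta n}$.

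When $\DD_f$ is large, we use the repeated factors of $f$ modulo the ramified primes. This means counting polynomials of height $H$ subject to congruences whose modulus may be as large as $H^{cn}$. We identify polynomials with binary forms of degree $n$.

\begin{prop}\label{pr:lattice}
For each prime $p$ in a finite set, let $w_p$ be a nonzero binary form over $\F_p$ of degree at most $n$. Suppose that $Q=\prod_p p^{\deg w_p}$ equals $H^{\sigma n}$ with $\sigma\leq 1/4$. Then the number of $f\in\FF_n(H)$ which are divisible by $w_p$ modulo $p$ for every $p$ in the set is
\[
\ll H^{n+1}Q^{-1+4\sigma}.
\]
\end{prop}

There is no averaging here. Irreducibility is essential, since the multiples of $x$ satisfy the condition with $w_p=x$ for every $p$.

The division into small and large $\DD_f$, and the use of the missing transposition, follow \cite{bhar}. The proof of Theorem~\ref{th:small} starts from the idea of \cite{ev} of attaching to a field several small integers in general position. We count the resulting points by the determinant method of Bombieri--Pila~\cite{bp}, in the $p$-adic form developed by Heath-Brown~\cite{hb} and Salberger~\cite{sal}. Proposition~\ref{pr:lattice} is modelled on Max Noether's bound for special divisors on a plane curve~\cite{hart}, and is proved with Hankel determinants.

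\section{Proof of Upper Bound for small discriminant}

Let $\alpha$ be a root of $f$. We will choose small integers $\beta_1,\dots,\beta_r$ in $K_f$ and reduce the $n$ conjugates of the point $(\alpha,\beta_1,\dots,\beta_r)$ modulo a prime $p$. There are $\ll p^{(r+1)n}$ possible results. The aim is to show that each comes from boundedly many $f$, for $p$ as small as possible. This requires polynomials whose values have small height and which separate the $n$ points to high order. Since $\alpha$ has small height, we can afford a large degree in the first variable, and then few further variables are needed.

Fix integers $1\leq a,r\leq n$ with $a2^r\geq n$. Write $\yy=(y_1,\dots,y_r)$, and let $V_d\subset\Z[x,\yy]$ consist of the polynomials of degree at most $ad$ in $x$ and total degree at most $2d$ in $\yy$. Let $Z$ be a set of $n$ points of $\A^{r+1}(k)$, where $k$ is a field, and let $J\subset k[x,\yy]$ be its ideal. We call $Z$ \emph{$T$-spread} if
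\begin{equation}\label{eq:spread}
V_{t+r}\otimes k\longrightarrow k[x,\yy]/J^t
\end{equation}
is surjective for $1\leq t\leq T$. This map records the Taylor coefficients of order less than $t$ at the points of $Z$. The entries of its matrix are therefore fixed integer polynomials in the coordinates of those points.

We need three lemmas.

\begin{lem}\label{le:spread}
Let $x_1,\dots,x_n\in\C$ be distinct. There are $\yy_1,\dots,\yy_n\in\C^r$ such that the set of points $(x_j,\yy_j)$ is $T$-spread for every $T$.
\end{lem}

\begin{proof}
Choose the $\yy_j$ in $\{0,1\}^r$, using each vertex at most $a$ times. For a vertex $w$, let $e_w(\yy)$ be the multilinear polynomial equal to $1$ at $w$ and to $0$ at the other vertices, and let $g_w(x)=\prod_{\yy_j=w}(x-x_j)$. Put $u_i=y_i^2-y_i$ and $U=(u_1,\dots,u_r)\subset J$. Every polynomial can be written uniquely as
\[
\sum_{\nu,w}u^\nu e_w(\yy)\,c_{\nu,w}(x)\qquad(\nu\in\Z_{\geq0}^r),
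\]
and $U^m$ consists of the sums in which only $|\nu|\geq m$ occurs.

We have $e_wg_w\in J$ and $e_w^t\equiv e_w \pmod U$, so that $u^\nu e_wg_w^t\in J^t+U^{|\nu|+1}$. Working modulo $J^t$, we may thus reduce each $c_{\nu,w}$ modulo $g_w^t$, first for $|\nu|=0$, then for $|\nu|=1$, and so on. The terms with $|\nu|\geq t$ lie in $J^t$ and may be dropped. What remains has degree less than $at$ in $x$ and at most $2(t-1)+r$ in $\yy$, so it lies in $V_{t+r}\otimes\C$.
\end{proof}

If $\Sigma$ is a finite set of points over a field of characteristic $0$, let $h_\Sigma(d)$ be the rank of the matrix of values of the monomials of $V_d$ on $\Sigma$.

\begin{lem}\label{le:div}
Let $\OO$ be the ring of integers of a finite unramified extension of $\Q_p$, with residue field $k$. Let $\Sigma\subset\A^{r+1}(\OO)$ be a finite set whose reduction lies in a $T$-spread set $Z\subset\A^{r+1}(k)$, and put $h=h_\Sigma$. If $r<d\leq T$, then every minor $\Delta$ of size $h(d)$ of the above matrix satisfies
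\[
\ord_p\Delta\geq\sum_{j=r+1}^{d}\bigl(h(d)-h(j)\bigr).
\]
\end{lem}

\begin{proof}
Let $I\subset\OO[x,\yy]$ be the preimage of the ideal of $Z$, and let $1\leq t\leq T$. By Nakayama's lemma, $V_{t+r}\otimes\OO$ surjects onto $\OO[x,\yy]/I^t$. The elements of $I^t$ take values in $p^t\OO$ on $\Sigma$. So $\OO[x,\yy]$ and $V_{t+r}\otimes\OO$ have the same image in $(\OO/p^t)^\Sigma$, and this image is generated by $h(t+r)$ elements.

As $\OO$ is a principal ideal domain, any subquotient of the image is also generated by $h(t+r)$ elements. Hence the square matrix defining $\Delta$ has at most $h(t+r)$ elementary divisors which are nonzero modulo $p^t$. At least $h(d)-h(t+r)$ of them are then divisible by $p^t$. Now sum over $1\leq t\leq d-r$.
\end{proof}

\begin{lem}\label{le:growth}
There is an integer $T$, depending only on $n$, with the following property. Let $\Sigma\subset\A^{r+1}(\C)$ be a finite set of points with distinct $x$-coordinates, put $h=h_\Sigma$, and suppose that
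\begin{equation}\label{eq:slow}
\sum_{j=r+1}^{d}\bigl(h(d)-h(j)\bigr)\leq\frac{d\,h(d)}{3}\qquad(r<d\leq T).
\end{equation}
Then $|\Sigma|\leq T$.
\end{lem}

\begin{proof}
Put $G(d)=h(1)+\dots+h(d)$. For $15r\leq d\leq T$, the hypothesis gives
\[
G(d)\geq(2d/3-r)h(d)\geq(3d/5)h(d),
\]
so $G(d-1)\geq(1-\frac{5}{3d})G(d)$. Now $G(15r)$ is bounded in terms of $n$, because $h(j)\leq\rank V_j$. It follows that $G(T)\leq CT^{5/3}$, where $C$ depends only on $n$.

If $|\Sigma|>T$, then $1,x,\dots,x^j$ are independent on $\Sigma$ for every $j\leq T$, and so $G(T)>T^2/2$. This is impossible once $T$ is large enough.
\end{proof}

We fix this $T$, and come to the main step.

\begin{prop}\label{pr:count}
For $X\geq1$, the number of $f\in\FF_n(H)$ with $\DD_f\leq X$ is $\ll(H^aX^2)^{3(r+1)}$.
\end{prop}

\begin{proof}
Let $f$ be such a polynomial, let $\alpha\in K_f$ be a root, and let $\rho_1,\dots,\rho_n$ be the embeddings of $K_f$ in $\C$. The ring of integers of a field of degree $n$ and absolute discriminant $\DD$ has a basis all of whose conjugates are $\ll\DD^{1/n}$~\cite{bstttz}. Let $\omega_1,\dots,\omega_n$ be such a basis for $K_f$.

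Apply Lemma~\ref{le:spread} with $x_j=\rho_j(\alpha)$. For each $t\leq T$, choose a maximal minor of \eqref{eq:spread} which is nonzero at the resulting configuration. With the $x_j$ held fixed, the product of these minors is a nonzero polynomial $\Phi(\yy_1,\dots,\yy_n)$ of bounded degree. Put $\beta_k=\sum_ic_{ik}\omega_i$ and $\yy_j=(\rho_j\beta_1,\dots,\rho_j\beta_r)$. This is an invertible linear change of variables, so $\Phi$ becomes a nonzero polynomial in the $c_{ik}$. We can therefore choose integers $c_{ik}\ll1$ at which it takes a nonzero value $\delta$. Set
\[
Z_f=\{(\rho_j\alpha,\rho_j\beta_1,\dots,\rho_j\beta_r):1\leq j\leq n\}.
\]

Multiplying $\delta$ by a bounded power of the leading coefficient of $f$ gives an algebraic integer of degree at most $n!$, with conjugates at most $(HX)^{O(1)}$. Let $B_f$ be the product of its norm, the leading coefficient of $f$, and the discriminant of $f$. Then $0<|B_f|\leq(HX)^{O(1)}$. If $p\nmid B_f$, the coordinates of $Z_f$ are integral and unramified at $p$, and $Z_f$ reduces to a $T$-spread set $\bar Z_f\subset\A^{r+1}(\bar\F_p)$. Since $Z_f$ is Galois stable, $\bar Z_f$ is stable under Frobenius and does not depend on the embedding $\bar\Q\to\bar\Q_p$.

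Let $P=(C_0(H^aX^2)^{1/n})^3$, where $C_0\geq2$ is a constant to be chosen below. Each $B_f$ has $O(1)$ prime factors exceeding $P$. By Bertrand's postulate there is a list of $O(1)$ primes $p$ with $P\leq p\ll P$, such that every $B_f$ is prime to one of them. Choose such a $p$ for each $f$, and sort the polynomials into classes according to the pair $(p,\bar Z_f)$. A Frobenius orbit of size $m$ can be chosen in at most $p^{(r+1)m}$ ways. So the number of classes is
\[
\ll P^{(r+1)n}\ll(H^aX^2)^{3(r+1)}.
\]

It remains to bound the size of a class. Let $\Sigma$ be the union of the sets $Z_f$ over the class. Its points have distinct $x$-coordinates, because distinct elements of $\FF_n(H)$ have no common root. Their coordinates generate a number field $E$ unramified at $p$. Put $h=h_\Sigma$, let $r<d\leq T$, and let $\Delta\in E$ be a nonzero minor of size $h(d)$ of the matrix of values of the monomials of $V_d$ on $\Sigma$.

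For a place $v$ of $E$, let $|\cdot|_v$ extend the usual absolute value on $\Q_v$, and put $n_v=[E_v:\Q_v]/[E:\Q]$. At a point $z=(\alpha,\beta_1,\dots,\beta_r)$ of $\Sigma$, each monomial of $V_d$ has $v$-adic absolute value at most $m_v(z)^d$, where
\[
m_v(z)=\max(1,|\alpha|_v)^a\max(1,|\beta_1|_v,\dots,|\beta_r|_v)^2.
\]
The Mahler measure of $f$ is $\ll H$, and the $\beta_k$ are algebraic integers with conjugates $\ll X^{1/n}$. Hence $\prod_vm_v(z)^{n_v}\ll(H^aX^2)^{1/n}$. The expansion of $\Delta$ has $h(d)!\leq(\rank V_1)^{d\,h(d)}$ terms, since $h(d)\leq\rank V_d\leq(\rank V_1)^d$.

We use these estimates at the places not above $p$, and Lemma~\ref{le:div} at the places above $p$. For a suitable $C_0$ depending only on $n$, the product formula gives
\[
p^{\sum_{j=r+1}^d(h(d)-h(j))}\leq\bigl(C_0(H^aX^2)^{1/n}\bigr)^{d\,h(d)}\leq p^{d\,h(d)/3}.
\]
This is \eqref{eq:slow}. By Lemma~\ref{le:growth} we have $|\Sigma|\leq T$, so the class has at most $T/n$ members.
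\end{proof}

To deduce Theorem~\ref{th:small}, take $r=\lceil\log_2\lambda\rceil$ and $a=\lceil n/\lambda\rceil$. Then $a2^r\geq n$. Moreover $a\leq2n/\lambda$, so $H^a\leq X^2$. Proposition~\ref{pr:count} now gives the bound $X^{12(r+1)}$, and $r+1\leq\log_2(4\lambda)$.

\begin{rem}
A field of absolute discriminant at most $X$ is generated by a bounded integral combination of the $\omega_i$, whose minimal polynomial has height $\ll X$. So the extreme case $\lambda=n$ covers all fields, and gives $N_n(X)\ll X^{12\log_2(4n)}$. The argument does not give an absolute exponent for $N_n(X)$. In what follows we use the opposite extreme, where $\lambda$ is fixed.
\end{rem}

\section{Proof of Upper Bound for groups without transpositions}

We first prove Proposition~\ref{pr:lattice} and then combine it with Theorem~\ref{th:small}. We end with two remarks on the reach of the method.

Write $R_m$ for the space of binary forms of degree $m$, and $\|\cdot\|$ for the largest absolute value of a coefficient. Let $s$ be a nonzero linear functional on $R_n$ over any field. The forms $g$ with $s(gR_{n-\deg g})=0$, together with all forms of degree greater than $n$, make up a homogeneous ideal $\Ann(s)$. By a theorem of Sylvester and Macaulay~\cite[\S1.3]{ik}, this ideal is generated by two forms, of degrees $t$ and $n+2-t$ for some $1\leq t\leq n/2+1$. We call $t$ the \emph{rank} of $s$. The pairing $(g,g')\mapsto s(gg')$ on $R_m\times R_{n-m}$ is given in the monomial bases by a Hankel matrix, whose rank is at most $t$.

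Keep the notation of Proposition~\ref{pr:lattice}, and let $q$ be the product of the primes in the set. Let $\Lambda\subset R_n(\Z)$ be the lattice of forms divisible by $w_p$ modulo $p$ for all $p\mid q$. It has index $Q\leq H^{n/4}$. Let $\mu_0\leq\dots\leq\mu_n$ be its successive minima for $\|\cdot\|$.

\begin{lem}\label{le:minimum}
If $\Lambda$ contains an element $f$ of $\FF_n(H)$, then $\mu_n\ll HQ^{4/n}$.
\end{lem}

\begin{proof}
Suppose first that $\deg w_p\leq3n/4$ for all $p$. Let $s$ be a shortest nonzero vector of the dual lattice, regarded as a functional on $R_n(\Q)$. Let $1/L$ be its largest absolute value on a monomial. Mahler's transference theorem~\cite[Ch.~VIII]{cassels} gives $\mu_n\ll L$, so we may assume $L\geq nH$. Let $t$ be the rank of $s$, and let $g\in\Ann(s)$ be an integral form of degree $t$ with coprime coefficients.

Since $qR_n(\Z)\subset\Lambda$, the functional $qs$ is integral. For $p\mid q$, let $\bar s_p$ be its reduction modulo $p$, and let $t_p$ be the rank of $\bar s_p$, with $t_p=0$ if $\bar s_p=0$. Every multiple of $w_p$ of degree $n$ lifts to $\Lambda$, so $w_p$ annihilates $\bar s_p$. Hence $t_p\leq\deg w_p$, and
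\[
Q':=\prod_{p\mid q}p^{t_p}\leq Q.
\]

Let $M$ be the Hankel matrix of $s$ on $R_{t-1}\times R_{n-t+1}$. It has rank $t$, and its kernel in $R_{n-t+1}$ is $gR_{n-2t+1}$. The integral matrix $qM$ has rank at most $t_p$ modulo $p$. So the maximal minors of $M$ lie in $(1/Q')\Z$. They are not all zero, and they are at most $t!L^{-t}\leq H^{-t}$ in absolute value. Therefore $H^t\leq Q$, and so $t\leq n/4$.

Up to signs, the vector of maximal minors of $M$ is proportional to the Pl\"ucker vector of the lattice $gR_{n-2t+1}(\Z)$. By Gauss's lemma this Pl\"ucker vector is primitive. So $Q'$ times the vector of minors is a nonzero integer multiple of it. Its length is $\gg\|g\|^{n-2t+2}$, by homogeneity and compactness, because multiplication by a nonzero real form is injective. We conclude that
\begin{equation}\label{eq:lower}
L^t\|g\|^{n-2t+2}\ll Q'.
\end{equation}
In particular $\|g\|\ll Q^{2/n}$.

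We next bound $Q'$ from above. Suppose $t_p>0$. The reduction of $g$ is a nonzero element of $\Ann(\bar s_p)$, so $t_p\leq t\leq n/4$. The second generator of $\Ann(\bar s_p)$ thus has degree greater than $3n/4$. It follows that the first generator, of degree $t_p$, divides both $w_p$ and the reduction of $g$. So $f$ and $g$ have a common factor of degree $t_p$ modulo $p$, and their Sylvester matrix has corank at least $t_p$ there. Hence $Q'$ divides $\Res(f,g)$. This resultant is nonzero, since $f$ is irreducible of degree $n>t$. Therefore
\begin{equation}\label{eq:upper}
Q'\leq|\Res(f,g)|\ll H^t\|g\|^n.
\end{equation}
Comparing \eqref{eq:lower} with \eqref{eq:upper} gives $L\ll H\|g\|^2\ll HQ^{4/n}$.

In general, let $q_0$ be the product of the primes with $\deg w_p>3n/4$. Let $\Lambda_1$, of index $Q_1$, be the lattice defined by the other primes. Then $f\in\Lambda_1$, $q_0\Lambda_1\subset\Lambda$, and $q_0\leq(Q/Q_1)^{4/(3n)}$. Applying the case already treated to $\Lambda_1$, we get $\mu_n\ll q_0HQ_1^{4/n}\leq HQ^{4/n}$.
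\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:lattice}]
We may assume that $\Lambda$ meets $\FF_n(H)$. Minkowski's second theorem gives $Q\ll\prod\mu_i\leq Q$. Every $\mu_i$ is at least $1$, so at most $\sigma n$ of the minima exceed $H$. By Lemma~\ref{le:minimum}, the number of vectors of $\Lambda$ with norm at most $H$ is
\[
\ll\prod_{i=0}^n\max(1,H/\mu_i)\ll\frac{H^{n+1}}{Q}\prod_{\mu_i>H}\frac{\mu_i}{H}\ll\frac{H^{n+1}}{Q}\,Q^{4\sigma}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Put $B=H^{n/128}$; we may assume that $H$ is large. By Theorem~\ref{th:small} with $\lambda=128$, the number of $f$ with $\DD_f\leq B$ is $\ll B^{108}=H^{27n/32}$, which is acceptable. So let $f$ satisfy the hypotheses, with $\DD_f>B$.

For a prime $\pp$ of $K_f$ above $p$, write $e_\pp$ and $d_\pp$ for its ramification index and residue degree. Write the root of $f$ as $(\xi:\eta)$, with $\xi,\eta$ coprime integers of the completion at $\pp$. Let $\phi_\pp$ be the norm of the linear form $\eta x-\xi y$ from the residue field to $\F_p$. This is a nonzero form of degree $d_\pp$, and the norm of $\eta x-\xi y$ from the completion to $\Q_p$ reduces to $\phi_\pp^{e_\pp}$. By Gauss's lemma, the product of these local norms is a unit multiple of $f$. Thus, up to a nonzero scalar,
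\begin{equation}\label{eq:factor}
f\equiv\prod_{\pp\mid p}\phi_\pp^{e_\pp}\pmod p.
\end{equation}

The primes $p\leq n$ contribute a factor at most $C$ to $\DD_f$, where $C\geq1$ depends only on $n$. For $p>n$ the ramification is tame, so $\ord_p\DD_f=\sum_{\pp\mid p}(e_\pp-1)d_\pp$. This sum cannot equal $1$, since inertia at $p$ would then be generated by a transposition.

List the ramified primes $\pp$ above rational primes $p>n$, repeating each $e_\pp-1$ times and keeping those above the same $p$ together. The product of their norms exceeds $B/C$, and each norm is at most $B$. Take the shortest initial segment whose product of norms is at least $B/C$. If the last rational prime reached divides this product exactly once, include one more entry, which lies above the same prime. We obtain an ideal $\prod\pp^{a_\pp}$, with $1\leq a_\pp\leq e_\pp-1$ for the primes that occur. Its norm $N$ is squarefull, and
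\[
B/C\leq N\leq B^3.
\]

For $p\mid N$, put $w_p=\prod\phi_\pp^{a_\pp+1}$, the product being over the primes above $p$ that occur. By \eqref{eq:factor}, $w_p$ divides $f$ modulo $p$. If $N_0=\prod\N\pp$, again over the primes that occur, then
\[
Q=\prod_{p\mid N}p^{\deg w_p}=NN_0\leq N^2.
\]

Now fix $N=H^{\nu n}$. At each $p\mid N$ there are $O(1)$ possibilities for the list of pairs $(d_\pp,a_\pp)$, so there are $\ll H^\epsilon$ in all. These lists determine $N_0$, and given them the forms $\phi_\pp$ can be chosen up to scalars in $\ll N_0H^\epsilon$ ways. For each choice, Proposition~\ref{pr:lattice} applies with $\sigma\leq2\nu\leq3/64$. So the number of $f$ giving rise to $N$ is
\[
\ll H^{n+1+2\epsilon}N^{-1}H^{16\nu^2n}.
\]

There are $\ll Y^{1/2}$ squarefull integers up to $Y$. Summing over $N$ in dyadic ranges, we find that the number of $f$ is
\[
\ll H^{n+1+3\epsilon}\max_{1/128\leq\nu\leq3/128}H^{(16\nu^2-\nu/2)n}.
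\]
The convex function $16\nu^2-\nu/2$ equals $-3/1024$ at both endpoints. Since $3/1024>1/400$, the theorem follows.
\end{proof}

\begin{rem} (Square factors of the discriminant)
Proposition~\ref{pr:lattice} remains true if, at some primes, the condition is instead that $f\in(p,\ell)^2$ for a linear form $\ell$ which is nonzero modulo $p$. Such a prime contributes $p^3$ to $Q$.

Only Lemma~\ref{le:minimum} needs checking. If $ps$ is $p$-integral, its proof applies with $w_p=\ell^2$. Otherwise, after a change of variables over $\Z_p$, the value $s(y^n)$ has valuation $-2$ and $s$ is integral on the other monomials. The minors of $M$ then have valuation at least $-2$. Also $p^2$ divides $f(0,1)$ and $g(0,1)$, and hence $\Res(f,g)$. So the proof goes through with $p^2$ as the $p$-part of $Q'$.

Let $m=H^{\nu n}$ be squarefree, with $\nu\leq1/12$. Summing over the choices of $\ell$, we see that $\ll H^{n+1+\epsilon}m^{-2+36\nu}$ elements of $\FF_n(H)$ satisfy such a condition at every $p\mid m$. These include the polynomials whose discriminant is weakly divisible by $m^2$ in the sense of \cite{bsw}.
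\end{rem}

\begin{rem}\label{rem:large} (Large ramified primes)
The second hypothesis of Theorem~\ref{th:main} was used only to find a divisor of the different of suitable size. The case that escapes us is typified by $\DD_f=p^2$, where $p$ is a prime near $H^{n-1}$ and $f$ has two double roots modulo $p$. The corresponding lattices then outnumber the polynomials of height $H$, so no estimate for individual lattices can help.

Without that hypothesis, a saving proportional to $n$ is the most one could hope for. If $n$ is even, $g$ is monic of degree $n/2$, and $(-1)^{n/2}g(0)$ is a square, then $g(x^2)$ has square discriminant. There are $\gg H^{(n-1)/2}$ irreducible polynomials of this kind in $\FF_n(H)$.
\end{rem}

\end{document}
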